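\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PR}{\mathrm{PSL}_2(\RR)}
\newcommand{\PC}{\mathrm{PSL}_2(\CC)}
\newcommand{\PG}{\mathrm{PGL}_2(\RR)}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\gen}[1]{\langle #1\rangle}

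\begin{document}

\title{The Cohomology of the Space of Geometric Limits of Kleinian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the global topology of the Chabauty space of $\PC$. We prove that the compactly supported cohomology of the space of all non-elementary Kleinian groups is computed by a complex made only of finitely generated groups with their algebraic topology. We then show that the component of the trivial group has rational \v{C}ech cohomology of countably infinite dimension in every positive degree. The space of framed hyperbolic $3$-manifolds of infinite volume turns out not to be simply connected: its fundamental group maps onto the uncountable group $\ZZ^{\NN}$.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro}

Chabauty \cite{Cha} introduced a compact topology on the set of closed subgroups of a locally compact group. The resulting space is understood for very few groups. For $\RR^2$ it is a $4$-sphere \cite{PH}, and for $\RR^n$ it is simply connected \cite{Klo}. In $\PR$, Baik and Clavier \cite{BC1} described the closure of the one-generator subgroups, which is again simply connected. Biringer, Lazarovich and Leitner \cite{BLL} went on to the elementary subgroups and the lattices of $\PR$, and Warakkagun \cite{War} proved that its torsion-free discrete subgroups form a path connected space.

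The case that matters for hyperbolic $3$-manifolds is the Chabauty space $\cC$ of $\PC$, where limits are called geometric limits. Baik and Clavier raised the problem of understanding this space as a whole \cite{BC1}, and they treated its abelian part in \cite{BC2}. The difficulty is that geometric limits are usually much larger than algebraic ones, and are often infinitely generated. The strongest global result we know of is due to Zevenbergen \cite{Zev}. It concerns the space $\cH\subset\cC$ of torsion-free discrete groups of infinite covolume, that is, of framed hyperbolic $3$-manifolds of infinite volume. He shows that $\cH$ is connected but not path connected.

In this paper we go from connectivity to cohomology in all degrees. Our first result is that the gap between the two kinds of limit is invisible to cohomology: the compactly supported cohomology of the space of non-elementary Kleinian groups equals that of an explicit complex in which only finite generating sets and algebraic convergence appear.

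We then construct classes. Each cocompact lattice gives an isolated component of $\cC$, so the real question concerns the component $\cC_0$ of the trivial group. We prove that \emph{every Betti number of $\cC_0$ in positive degree is infinite}. The classes of degree at most $6$ come from hyperbolic $3$-manifolds with totally geodesic boundary, and the others from hyperbolic $2$-orbifolds. Degree $1$ already shows that the simple connectivity found in \cite{BC1,Klo} breaks down: $\cH$ has essential loops arbitrarily close to the trivial group, and its fundamental group is uncountable. The precise statements are collected in Section \ref{glu}.

The paper is organized as follows.

Section \ref{prelim}. We recall J\o rgensen's theorems and the formal properties of compactly supported cochains, and we introduce two families of Kleinian groups, called rigid and planar.

Section \ref{overview}. We explain informally why these families should carry cohomology.

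Section \ref{key}. We compare the algebraic and the geometric topology. See Proposition \ref{compare}.

Section \ref{classes}. We construct the classes, first in the rigid case and then in the planar case, and we bound the effect of the elementary groups.

Section \ref{glu}. We combine the three cases into the main theorem and draw corollaries.

Section \ref{future}. We say what remains open.

\section{Preliminaries}
\label{prelim}

\subsection{The Chabauty topology}

Put $G=\PC$. A sequence $\Gamma_k$ converges to $\Gamma$ in $\cC$ if every element of $\Gamma$ is a limit of elements $g_k\in\Gamma_k$, and every accumulation point of such a sequence $g_k$ lies in $\Gamma$. The same rule makes the closed subsets of any second countable locally compact Hausdorff space into a compact metrizable space. Fix $o\in\HH^3$, and let $B_r=\{g\in G: d(o,go)<r\}$.

Let $\cK\subset\cC$ be the set of non-elementary discrete groups, with torsion allowed. Since $G$ has no small subgroups, all closed subgroups near a given discrete one meet a fixed neighborhood of $1$ trivially. Containing two loxodromics with no common fixed point is also an open condition. Hence $\cK$ is open in $\cC$.

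A discrete group with non-empty domain of discontinuity is joined to the trivial group by a path of conjugates: move the base point towards a point of that domain with trivial stabilizer. All such groups therefore lie in $\cC_0$.

\begin{lem}[J\o rgensen]
\label{jor}
\begin{itemize}
\item[(1)] For each $r$ there is a neighborhood $V$ of $1$ such that $\Gamma\cap V=\{1\}$ for every discrete group $\Gamma$ for which $\gen{\Gamma\cap B_r}$ is non-elementary.
\item[(2)] The $n$-tuples that generate a member of $\cK$ form a closed subset of $G^n$.
\end{itemize}
\end{lem}
\begin{proof}
Part (2) is the theorem of \cite{JK}. For (1), let $g\in\Gamma$ be non-trivial and very close to $1$. By J\o rgensen's inequality \cite{Jor}, $\gen{g,h}$ is elementary for all $h\in\Gamma\cap B_r$. The order of $g$ is at least $7$, possibly infinite, so each such $h$ preserves the fixed point set of $g$ on the sphere. Thus $\gen{\Gamma\cap B_r}$ is elementary.
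\end{proof}

\begin{defn}
A subset $\cX\subset\cK$ is \emph{hereditary} if it is closed in $\cK$ and contains every non-elementary subgroup of each of its members.
\end{defn}

Examples are $\cK$ and its torsion-free part. For hereditary $\cX$, let $R=R(\cX)\subset\bigsqcup_nG^n$ be the space of finite tuples $x$ with $\gen{x}\in\cX$. Define
\[
E=\{(x,\Gamma)\in R\times\cX:\gen{x}\subset\Gamma\},
\]
with projections $a:E\to R$ and $b:E\to\cX$.

\begin{lem}
\label{basic}
The set $R$ is closed in $\bigsqcup_nG^n$. For each word $u$ in $n$ letters, the set of $n$-tuples $x\in R$ with $u(x)=1$ is open and closed in $R$. The map $a$ is proper, and $b$ is a local homeomorphism.
\end{lem}
\begin{proof}
Let $(x_k,\Gamma_k)\in E$ with $x_k\to x$ in $G^n$, and pass to a subsequence with $\Gamma_k\to\Gamma$. By Lemma \ref{jor}, $\Gamma$ is discrete and its subgroup $\gen{x}$ is non-elementary. So $\Gamma$ and $\gen{x}$ lie in $\cX$. This shows that $R$ is closed and that $a$ is proper. The claim about words follows from Lemma \ref{jor}(1). Finally, if $(x,\Gamma)\in E$, every $\Gamma'\in\cX$ near $\Gamma$ contains exactly one tuple $x'$ near $x$. It depends continuously on $\Gamma'$ and generates a non-elementary group, so $x'\in R$.
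\end{proof}

For a finitely presented group $\Lambda$, let $R(\Lambda)$ be the space of homomorphisms $\Lambda\to G$ with image in $\cK$. By Lemma \ref{basic}, a choice of generators identifies it with an open and closed subset of $R(\cK)$. The action of $G$ on $R(\Lambda)$ by conjugation is free and proper. Let $DF(\Lambda)\subset R(\Lambda)$ be the set of faithful representations. Enumerate the non-trivial elements of $\Lambda$, and let $U_j\subset R(\Lambda)$ be the set where the first $j$ of them survive. Then
\begin{equation}
\label{clopen}
DF(\Lambda)=\bigcap_j U_j,\qquad\text{and each $U_j$ is open, closed and $G$-invariant.}
\end{equation}

\subsection{Cochains with compact support}
\label{cochains}

Cohomology means \v{C}ech (equivalently, sheaf) cohomology, with integer coefficients unless others are shown. In this subsection all spaces are locally compact, Hausdorff and second countable. Let $C^q(X)$ be the group of compactly supported sections of the sheaf of Alexander--Spanier $q$-cochains on $X$. The complex $C(X)$ computes $H_c^*(X)$. We use the following standard facts; see \cite{Bre}.
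\begin{itemize}
\item A proper map $g$ induces a chain map $g^*$. A local homeomorphism $f$ induces a chain map $f_!$ by summing germs over fibers. For an open inclusion, $f_!$ is extension by zero.
\item (Base change.) If $f',g'$ complete $f,g$ to a fiber product, then $g^*f_!=f'_!\,g'^*$.
\item If $Y\subset X$ is closed, then $C(X)/C(X\setminus Y)\to C(Y)$ is a quasi-isomorphism.
\item (Continuity.) Cohomology takes inverse limits of compact spaces to direct limits.
\end{itemize}

Let $X_\bullet=(X_p)_{p\ge0}$ be a simplicial space whose face maps $d_i$ are local homeomorphisms. We write $\Tot X_\bullet$ for the total complex $\bigoplus_{p,q}C^q(X_p)$. It is graded by $q-p$, and its differential combines the coboundary with $\sum_i(-1)^i(d_i)_!$. The parts with $p\le P$ are subcomplexes that exhaust it. Hence a map of such double complexes which is a quasi-isomorphism for each $p$ is a quasi-isomorphism of total complexes.

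\begin{lem}[Descent]
\label{descent}
Let $f:X\to Y$ be a surjective local homeomorphism with $\dim Y<\infty$, and let $X_p$ be the $(p+1)$-fold fiber product of $X$ over $Y$. The map $\Tot X_\bullet\to C(Y)$, equal to $f_!$ for $p=0$ and to zero for $p>0$, is a quasi-isomorphism.
\end{lem}
\begin{proof}
Let $f_p:X_p\to Y$ be the projection. The sheaves $(f_p)_!\ZZ$ form a resolution of the constant sheaf on $Y$, since each stalk is the chain complex of a simplex. The part $p\le P$ of $\Tot X_\bullet$ computes the compactly supported hypercohomology of this resolution cut off at $P$. The truncated complex has just one extra cohomology sheaf, in degree $-P$. So we obtain $H_c^*(Y)$ in all degrees above $\dim Y-P$. Now let $P\to\infty$.
\end{proof}

\subsection{Two families of groups}
\label{objects}

Call $\Lambda\in\cK$ \emph{rigid} if it is torsion-free and the convex core of $\HH^3/\Lambda$ is a compact $3$-manifold with non-empty totally geodesic boundary. Then $\Lambda$ has finite index in its normalizer $N(\Lambda)$. The conjugate $g\Lambda g^{-1}$ tends to the trivial group as $g$ leaves the compact subsets of $G/N(\Lambda)$. So the conjugacy class
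\[
\cF(\Lambda)\cong G/N(\Lambda)
\]
is closed in $\cK$, and adding the trivial group to it gives its one-point compactification.

Call $\Lambda\in\cK$ \emph{planar} if it preserves a plane of $\HH^3$ and acts cocompactly on it. Thus $\Lambda$ is a cocompact lattice in a conjugate of $\PG=\mathrm{Isom}(\HH^2)$. In this case $\cF(\Lambda)$ denotes the set of all planar groups isomorphic to $\Lambda$, and $D(\Lambda)\subset DF(\Lambda)$ the set of isomorphisms onto such groups. We have $D(\Lambda)\cong\cT(\Lambda)\times G$, where the Teichm\"uller space $\cT(\Lambda)$ is an open cell. By Weil's theorem \cite{Wei}, the lattices close to a cocompact lattice are the images of isomorphisms close to its inclusion. Hence $D(\Lambda)\to\cF(\Lambda)$ is a covering with deck group $\Aut(\Lambda)$, and $\cF(\Lambda)$ is a connected manifold of dimension $6+\dim\cT(\Lambda)$.

\section{Overview for $\cC$}
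\label{overview}

This section is motivation only.

\subsection{Rigid groups}

Take a rigid group $\Lambda$ whose manifold has two ends, and carry a frame from one end to the other. This traces a loop in $\cC$ based at the trivial group. To see that the loop is essential, we want to count how often a moving frame crosses a copy of this manifold inside an arbitrary one.

The count is locally finite because $\Lambda$ has a compact space of deformations. It seems to be discontinuous, since a small change of the ambient group, such as a long Dehn filling, can turn an embedding of $\Lambda$ into a non-injective map. The remedy is \eqref{clopen}: we count all homomorphisms in an open and closed neighborhood of the faithful ones.

\subsection{Planar groups}

The families $\cF(\Lambda)$ of planar groups have arbitrarily large dimension. They are not closed in $\cK$, because pinching a curve leaves a proper subgroup in view. So a class on $\cK$ cannot simply be integrated over one of them. However, these families are closed for algebraic convergence. It is therefore enough to know that the two topologies have the same cohomology.

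A model for this is the set of subgroups of a finite group. The functions ``$\Gamma$ contains $\Lambda$'' form a basis of the functions on that set, because they are unitriangular with respect to cardinality. For Kleinian groups, the number of elements in $B_r$ will play the part of the cardinality.

\section{The key proposition}
\label{key}

Fix a hereditary set $\cX$, and let $R=R(\cX)$. Let $R_p$ be the set of $(x_0,\dots,x_p)\in R^{p+1}$ with $\gen{x_0}=\dots=\gen{x_p}$. We give it the following topology. At a given point, choose tuples of words $u_i,v_i$ with $x_i=u_i(x_0)$ and $x_0=v_i(x_i)$. By Lemma \ref{basic}, the equations $v_i(u_i(y))=y$ define an open subset of $R$. On it we have the map
\[
y\mapsto(y,u_1(y),\dots,u_p(y))\in R_p .
\]
Any two such maps agree on an open set, and we take them as charts. The space $R_p$ is Hausdorff, because it injects continuously into $R^{p+1}$. Each projection to $R=R_0$ is a local homeomorphism, and hence so is each face map of $R_\bullet$.

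\begin{defn}
The \emph{algebraic cohomology} $H^*_{\mathrm{alg}}(\cX)$ is the cohomology of $\Tot R_\bullet$.
\end{defn}

Up to indexing, this is the homology of an \'etale groupoid in the sense of Crainic and Moerdijk \cite{CM}. It involves neither geometric limits nor infinitely generated groups.

Define $\tau:\Tot R_\bullet\to C(\cX)$ to be $b_!a^*$ for $p=0$ and zero for $p>0$. By base change, $\tau(d_0)_!$ and $\tau(d_1)_!$ both pull a cochain back to $\{(x_0,x_1,\Gamma)\in R_1\times\cX:\gen{x_0}\subset\Gamma\}$ and push it to $\cX$. So $\tau$ is a chain map. Base change also shows that $\tau$ commutes with restriction to a smaller hereditary set.

\begin{prop}[Comparison]
\label{compare}
The map $\tau$ induces an isomorphism $H^*_{\mathrm{alg}}(\cX)\cong H_c^*(\cX)$.
\end{prop}

The proof is a form of M\"obius inversion. A similar triangularity argument is used in operator $K$-theory by Cuntz, Echterhoff and Li \cite{CEL}.

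\begin{proof}
\emph{Step 1: windows.} Let $\cX^r$ be the open set of $\Gamma\in\cX$ for which $\gen{\Gamma\cap B_r}$ is non-elementary. Call $\pi_r(\Gamma)=\Gamma\cap B_r$ the \emph{window} of $\Gamma$, and give $W^r=\pi_r(\cX^r)$ the topology of closed subsets of $B_r$.

The map $\pi_r$ is continuous on the compact closure $\overline{\cX}\subset\cC$. A member of $\overline{\cX}$ whose window lies in $W^r$ is discrete and non-elementary, so it belongs to $\cX^r$. Hence $W^r$ is open in the compact set $\pi_r(\overline{\cX})$, and $\pi_r:\cX^r\to W^r$ is proper. A group is determined by its windows, so the one-point compactification of $\cX$ is the inverse limit of those of the $W^r$. By continuity,
\[
H_c^*(\cX)=\varinjlim_r H_c^*(W^r).
\]

Let $R^r_p\subset R_p$ be the open set where all entries of all tuples lie in $B_r$. The complex $\Tot R_\bullet$ is the increasing union of the $\Tot R^r_\bullet$. Put
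\[
E^r=\{(x,w)\in R^r_0\times W^r:\text{all entries of $x$ lie in $w$}\}.
\]
Its projection to $R^r_0$ is proper, because $a$ is. The windows are uniformly separated by Lemma \ref{jor}(1), so its projection to $W^r$ is a local homeomorphism, as in Lemma \ref{basic}. Two tuples in $R_0^r$ that generate the same group lie in the same windows. We therefore get a chain map
\[
\tau^r:\Tot R^r_\bullet\to C(W^r)
\]
exactly as we got $\tau$. By base change, the $\tau^r$ form a map of direct systems whose limit in cohomology is $\tau$. It remains to show that each $\tau^r$ is a quasi-isomorphism.

\emph{Step 2: a finite filtration.} Fix $r$. For $x\in R^r_0$ and $w\in W^r$, put
\[
m(x)=\#(\gen{x}\cap B_r),\qquad m(w)=\#w .
\]
Both functions are bounded, by Lemma \ref{jor}(1). Both are lower semicontinuous, because $B_r$ is open. The first depends only on $\gen{x}$, so it is defined on each $R_p^r$.

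Filter both complexes by the cochains with compact support in the open sets $\{m\ge j\}$. On $E^r$ we have $\gen{x}\cap B_r\subset w$, so $\tau^r$ respects these finite filtrations. Let $X_p\subset R_p^r$ and $Y\subset W^r$ be the sets where $m=j$. The $j$-th graded pieces are quasi-isomorphic to $\Tot X_\bullet$ and $C(Y)$. By the five lemma, it suffices to treat the induced map between these two complexes.

\emph{Step 3: the graded pieces.} Define $f:X_0\to Y$ by $f(x)=\gen{x}\cap B_r$. This map is continuous. Indeed, the $j$ elements of $f(x)$ are words in $x$. At a nearby $x'\in X_0$ the same words give $j$ distinct elements of $B_r$, and there are no others since $m(x')=j$.

If $(x,w)\in E^r$ with $m(x)\ge j$ and $m(w)=j$, then $x\in X_0$ and $w=f(x)$. So the graph of $f$ is the open subset $\{m(x)\ge j\}$ of the part of $E^r$ over $Y$. It follows that $f$ is a local homeomorphism and, by base change, that the map induced by $\tau^r$ is $f_!$.

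Listing the elements of a window as a tuple shows that $f$ is onto. Moreover $f(x)=f(x')$ exactly when $\gen{x}=\gen{x'}$. Thus $X_p$ is the $(p+1)$-fold fiber product of $X_0$ over $Y$. The topologies agree, since the natural bijection is continuous and commutes with local homeomorphisms to $X_0$. Finally $\dim Y\le 6j$, and Lemma \ref{descent} finishes the proof.
\end{proof}

\section{Cohomology classes}
\label{classes}

\subsection{The rigid case}

Let $\Lambda$ be rigid, with convex core $M$, and put $\Sigma=\partial M$. The manifold $M$ is acylindrical. Let $AH_0(M)\subset DF(\Lambda)/G$ consist of the representations induced by an orientation-preserving homeomorphism from the interior of $M$ to the quotient manifold. For $\rho\in AH_0(M)$, let $\nu(\rho)\subset\Sigma$ be the union of its parabolic curves and ending laminations. We need the following known results; \cite{Can} is a survey.

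\begin{itemize}
\item[(A)] The space $DF(\Lambda)/G$ is compact \cite{Th1}, and $AH_0(M)$ is open and closed in it \cite{ACM,BCM}. By Mostow rigidity for the double of $M$, the inclusion $\rho_0$ is the only point of $AH_0(M)$ with rigid image.
\item[(B)] The length $\ell_\rho(\mu)$ is a continuous function of $\rho\in AH_0(M)$ and of the measured lamination $\mu$ on $\Sigma$. It vanishes exactly when the support $|\mu|$ lies in $\nu(\rho)$ \cite{Bro}.
\item[(C)] Let $L$ be the support of a measured lamination, possibly empty. Let $L^+$ be $L$ together with the boundary curves of the subsurfaces filled by its components that are not closed curves. Let $\Sigma_L$ be what remains of $\Sigma$ after removing these subsurfaces and $L^+$. The conformal boundary parametrizes $\{\rho:\nu(\rho)=L^+\}$ by a continuous bijection $q$ from the Teichm\"uller space $\cT(\Sigma_L)$. Existence is in \cite{Ohs}, and uniqueness is the ending lamination theorem \cite{BCM}.
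\end{itemize}

Call a compact space \emph{acyclic} if it has the cohomology of a point.

\begin{lem}
\label{acyclic}
The space $AH_0(M)$ is acyclic.
\end{lem}
\begin{proof}
By (B), the set $F_L=\{\rho\in AH_0(M):L\subset\nu(\rho)\}$ is compact. We prove that it is acyclic by induction on $\dim\cT(\Sigma_L)$. The lemma is the case $L=\emptyset$. If the dimension is zero, $F_L$ is a point by (C).

Otherwise let $\overline{\cT}$ be the Thurston compactification of $\cT(\Sigma_L)$, a closed ball. Define $Z\subset F_L\times\overline{\cT}$ by
\[
Z=\{(q(X),X):X\in\cT(\Sigma_L)\}\ \cup\ \{(\rho,[\mu]):\ell_\rho(\mu)=0\}.
\]
Suppose that $X_k\to[\mu]$ and $q(X_k)\to\rho$. There are measured laminations $\mu_k\to\mu$ whose lengths on $X_k$ tend to zero \cite{Th2}. Bers' inequality $\ell_{q(X)}\le2\ell_X$ and (B) then give $\ell_\rho(\mu)=0$. Hence $Z$ is closed.

The fiber of $Z\to F_L$ over $q(X)$ is a point. Over any other $\rho$, it is the non-empty simplex of projective measures carried by $\nu(\rho)\setminus L^+$. The fiber of $Z\to\overline{\cT}$ over an interior point is a point. Over $[\mu]$ it is $F_{L\cup|\mu|}$, which is acyclic by induction. The Vietoris--Begle theorem, applied to both projections, gives $H^*(F_L)\cong H^*(Z)\cong H^*(\overline{\cT})$.
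\end{proof}

Compactness of these deformation spaces is also the mechanism behind the path components found in \cite{Zev}. Here it produces cohomology.

\begin{prop}
\label{rigid}
If $\Lambda_1,\dots,\Lambda_s$ are pairwise non-conjugate rigid groups, the restriction map
\[
H_c^*(\cK)\longrightarrow\bigoplus_{i=1}^sH_c^*(\cF(\Lambda_i))
\]
is onto.
\end{prop}
\begin{proof}
A rigid group is torsion-free, word hyperbolic and one-ended, so it is not isomorphic to a proper subgroup of itself \cite{Sel}. We can therefore order the groups so that, for $j\le i$, every injective homomorphism $\Lambda_i\to\Lambda_j$ is onto. Fix $i$, and write $\Lambda=\Lambda_i$ and $N=N(\Lambda)$. It suffices to extend any class on $\cF(\Lambda)$ to a class on $\cK$ that vanishes on $\cF(\Lambda_j)$ for all $j<i$.

Let $DF_0\subset R(\Lambda)$ be the preimage of $AH_0(M)$, and let $O\subset DF_0$ be the $G$-orbit of $\rho_0$. The group $N$ acts on $\Lambda$ by conjugation, hence on $R(\Lambda)$, and it preserves $DF_0$ and $O$. The map $f:O\to\cF(\Lambda)$ taking a representation to its image is a regular covering with group $N$.

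Call $U\supset DF_0$ \emph{admissible} if it is open in $R(\Lambda)$, invariant under $G$ and $N$, and $U/G$ is compact. We claim that the sets $U/G$ form a neighborhood basis of $AH_0(M)$. By (A), a small compact neighborhood of $AH_0(M)$ has no faithful representation on its frontier. By \eqref{clopen} this frontier misses some $U_j/G$. Intersecting the neighborhood with $U_j/G$ gives a compact open set. As $N$ acts on $R(\Lambda)/G$ through the finite group $N/\Lambda$, we may intersect its translates. This proves the claim.

Next consider the pairs $(\rho,\Gamma)$ with $\rho\in R(\Lambda)$ and $\rho(\Lambda)\subset\Gamma\in\bigcup_{j\le i}\cF(\Lambda_j)$. They form a closed subset of $E$. Each $G$-orbit is open in this subset, because $b$ is a local homeomorphism. If $\rho\in DF_0$, then $\rho(\Lambda)=\Gamma$ by our ordering, and so $\rho\in O$ by (A). The remaining orbits form a closed set. Since $a$ is proper, their image in $R(\Lambda)$ is closed, and it is disjoint from $DF_0$. Thus for every small enough admissible $U$,
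\begin{equation}
\label{only}
\text{the only such pairs with $\rho\in U$ are the pairs $(\rho,f(\rho))$ with $\rho\in O$.}
\end{equation}

For a space $X$ with an action of $N$, let $B(X)=\Tot(X\times N^\bullet)$ be the bar complex. Consider the maps
\[
\varinjlim_U B(U)\longrightarrow B(DF_0)\longrightarrow B(O)\stackrel{f_!}{\longrightarrow}C(\cF(\Lambda)),
\]
of which the first two are restrictions. All three are quasi-isomorphisms. For the first, apply continuity to one-point compactifications. For the second, $DF_0$ is a principal bundle over $AH_0(M)$ with connected structure group $G$, so Lemma \ref{acyclic} and the Leray spectral sequence give $H_c^*(DF_0)\cong H_c^*(O)$. The third is Lemma \ref{descent}.

A given class on $\cF(\Lambda)$ therefore comes from a cocycle $c\in B(U)$, for some admissible $U$ that satisfies \eqref{only}. The map $b_!a^*:C(U)\to C(\cK)$ is $N$-invariant, since $N$ does not change the image of a representation. Extended by zero for $p>0$, it is a chain map $B(U)\to C(\cK)$. By base change and \eqref{only}, the image of $c$ restricts to the given class on $\cF(\Lambda)$, and to zero on $\cF(\Lambda_j)$ for $j<i$.
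\end{proof}

To apply this we need examples whose cohomology is not killed by symmetries.

\begin{lem}
\label{examples}
There are rigid groups $\Lambda$ of arbitrarily large injectivity radius such that $\cF(\Lambda)\cong\mathrm{int}(M')\times\mathrm{SO}(3)$, where $M'$ is a compact orientable hyperbolic $3$-manifold with disconnected totally geodesic boundary. For these groups, $H_c^k(\cF(\Lambda);\QQ)\neq0$ for $1\le k\le6$.
\end{lem}
\begin{proof}
Start with any rigid group whose convex core has disconnected boundary. The stabilizer $\widehat\Delta$ of its limit set is discrete and contains it with finite index. By residual finiteness, our group has a finite index subgroup $\Delta$ which is normal in $\widehat\Delta$ and has injectivity radius as large as we wish. Let $M'$ be the convex core of $\Delta$. Its boundary is disconnected. No boundary component is hyperelliptic, since hyperelliptic surfaces have uniformly bounded systole.

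We claim that no non-trivial $h\in\widehat\Delta/\Delta$ acts as a scalar on $H^1(M';\QQ)$. Such a scalar would be $\pm1$. The image of $H^1(M';\QQ)$ in $H^1(\partial M';\QQ)$ is Lagrangian, and $h$ is symplectic of finite order, so $h$ would act by $\pm1$ on all of $H^1(\partial M';\QQ)$. It would then restrict to the identity or to a hyperelliptic involution on each boundary component. Both are impossible.

For a large prime $p$ there is consequently a non-zero class $\xi\in H^1(M';\ZZ)\otimes\ZZ/p$ that is not an eigenvector of any such $h$. Let $\Lambda$ be the kernel of $\xi:\Delta\to\ZZ/p$. Its normalizer lies in $\widehat\Delta$ and preserves the line spanned by $\xi$, so it equals $\Delta$. Thus $\cF(\Lambda)$ is the frame bundle of $\HH^3/\Delta$, which is trivial. The last assertion follows from the K\"unneth formula, since $H^k(M',\partial M';\QQ)\ne0$ for $k=1,2,3$.
\end{proof}

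\subsection{The planar case}

For planar $\Lambda$, let $P(\Lambda)\subset R(\cK)$ be the set of tuples that generate a member of $\cF(\Lambda)$.

\begin{lem}
\label{closed}
The set $P(\Lambda)$ is closed in $R(\cK)$, and $x\mapsto\gen{x}$ is a local homeomorphism $f:P(\Lambda)\to\cF(\Lambda)$.
\end{lem}
\begin{proof}
Let $x_k\in P(\Lambda)$ converge to $x\in R(\cK)$, and put $\Gamma_k=\gen{x_k}$. Since $\gen{x}$ is non-elementary, the invariant planes converge. After conjugating by elements that tend to $1$, we may assume that they are all the same plane. Fix a point $y$ in it.

Suppose that the $\Gamma_k$ contain hyperbolic elements $g_k$ with translation length tending to zero. By Lemma \ref{jor}(1), the distance from $y$ to the $\Gamma_k$-translates of the axis of $g_k$ tends to infinity. The entries of $x_k$ move $y$ a bounded distance, so for large $k$ they preserve the complementary region of these translates that contains $y$. Then $\Gamma_k$ preserves a convex set lying in a half-plane, which contradicts cocompactness.

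So translation lengths are bounded below. The $\Gamma_k$ also have equal covolume and bounded torsion, hence quotients of bounded diameter. A subsequence converges to a cocompact lattice $\Gamma$, and by Weil's theorem there are isomorphisms $\rho_k:\Gamma\to\Gamma_k$ converging to the inclusion. Uniform discreteness gives $x_k=\rho_k(x)$ for large $k$. Therefore $\gen{x}=\Gamma\in\cF(\Lambda)$. This shows that $P(\Lambda)$ is closed and that $f$ is continuous, with local inverse $\rho(\Gamma)\mapsto\rho(x)$.
\end{proof}

Let $\cX\supset\cF(\Lambda)$ be hereditary. Restriction to $P(\Lambda)$ followed by $f_!$, extended by zero for $p>0$, is a chain map $\Tot R_\bullet\to C(\cF(\Lambda))$, because $fd_0=fd_1$. Composing with the inverse of the isomorphism of Proposition \ref{compare}, we obtain
\[
\mathrm{res}_\Lambda:H_c^*(\cX)\longrightarrow H_c^*(\cF(\Lambda)).
\]
This replaces the restriction map, which is unavailable because $\cF(\Lambda)$ need not be closed in $\cX$.

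\begin{prop}
\label{planar}
Let $\Lambda_1,\dots,\Lambda_s$ be pairwise non-isomorphic planar groups, and put $k_i=\dim\cF(\Lambda_i)$. There are classes $c_i\in H_c^{k_i}(\cK)$ with the following property. For every hereditary $\cX$ containing all the $\cF(\Lambda_j)$, the class $\mathrm{res}_{\Lambda_j}(c_i|_{\cX})$ is zero if $j\ne i$, and generates $H_c^{k_i}(\cF(\Lambda_i))$ if $j=i$.
\end{prop}
\begin{proof}
Fix $i$ and write $\Lambda=\Lambda_i$, acting on its plane $\HH^2$. Choose a normal subgroup $\Lambda'$ of finite index that uniformizes a closed orientable surface. We will write down $k_i$ equations that have a compact set of solutions near $DF(\Lambda)$, and exactly one solution in $D(\Lambda)$.

The first equations come from harmonic maps, following Hitchin \cite{Hit} and Wolf \cite{Wol}. Each $\rho\in R(\Lambda)$ has a unique equivariant harmonic map $\HH^2\to\HH^3$, which depends continuously on $\rho$ \cite{Don}. Let $\Phi(\rho)$ be the trace-free part of the pulled back metric. It lies in the finite dimensional space $Q$ of $\Lambda$-invariant real parts of holomorphic quadratic differentials. For $\Lambda'$, Wolf's theorem says that $\Phi$ is a homeomorphism from Teichm\"uller space to the corresponding vector space. Taking fixed points of $\Lambda/\Lambda'$, we see that $\Phi:\cT(\Lambda)\to Q$ is a homeomorphism.

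If $\Phi(\rho)=0$, the pulled back metric is conformal and has curvature at most $-1$ away from its zeros. By the Ahlfors--Schwarz lemma the harmonic map is $1$-Lipschitz, so a conjugate of $\rho$ lies in a fixed bounded set. With Lemma \ref{jor}(2), this shows that $\Phi^{-1}(0)/G$ is compact.

The remaining six equations fix the conjugation. Let $h\in\Lambda'$ represent a primitive non-simple closed curve, and let $h'$ be a conjugate of $h$ that does not commute with it. In a Kleinian surface group every parabolic is a power of a simple curve, as one sees from a relative compact core \cite{McC}. So $DF(\Lambda)$ lies in the open set $\Omega\subset R(\Lambda)$ where $\rho(h)$ and $\rho(h')$ are loxodromic with no common fixed point. For $\rho\in\Omega$, let $\Psi(\rho)\in G$ send $0,\infty,1$ to the repelling point of $\rho(h)$, the attracting point of $\rho(h)$ and the attracting point of $\rho(h')$. The map $\Psi$ is continuous and $G$-equivariant. Hence
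\[
(\Phi,\Psi):\Omega\to Q\times G
\]
restricts to a homeomorphism on $D(\Lambda)$.

Let $Y$ be the union of $R(\Lambda)\setminus\Omega$ and of the sets $R(\Lambda)\cap P(\Lambda_j)$ with $j\ne i$. It is closed by Lemma \ref{closed}, $G$-invariant, and disjoint from $DF(\Lambda)$. By \eqref{clopen} and compactness, $U_l\cap\Phi^{-1}(0)$ misses $Y$ for some $l$. On the open set $V=U_l\setminus Y$, the preimage of $(0,1)$ under $(\Phi,\Psi)$ is homeomorphic to $(U_l\cap\Phi^{-1}(0))/G$, so it is compact. The local orientation class of $Q\times G$ at $(0,1)$ therefore pulls back to a class in $H_c^{k_i}(V)$. Represent it by a cocycle $z$, extend $z$ by zero to $R(\cK)$, and let $c_i$ be the class of $\tau(z)$.

Since $\tau$ commutes with restriction to $\cX$, the class $\mathrm{res}_{\Lambda_j}(c_i|_{\cX})$ is represented by $f_!(z|_{P(\Lambda_j)})$. For $j\ne i$ this is zero, because $V$ misses $P(\Lambda_j)$. As $\Lambda$ is Hopfian, $V\cap P(\Lambda)=D(\Lambda)$. There $z$ represents the class dual to a point, and its push-forward is the class dual to a point of $\cF(\Lambda)$.
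\end{proof}

\subsection{The elementary case}

To pass from $\cK$ to $\cC$, we must control the limits of plane-preserving groups that leave $\cK$. Let $S$ be a finite set of primes, all at least $7$. Let $\cX_S$ be the set of groups in $\cK$ that preserve a plane and whose elliptic elements have order in $S\cup\{2\}$. This set is hereditary: along a sequence converging in $\cK$ the planes converge, and an elliptic of the limit is approximated by elliptics of the same order.

Let $\cE_S\subset\cC$ be the set of closed subgroups that are conjugate into one of
\[
L_1=\{z\mapsto tz^{\pm1}:t\in\RR^*\},\qquad L_2=\{z\mapsto\pm z+t:t\in\RR\},\qquad D_p\quad(p\in S),
\]
where $D_p$ is dihedral of order $2p$.

\begin{lem}
\label{elem}
The sets $\cE_S$ and $\cX_S\cup\cE_S$ are compact subsets of $\cC_0$. We have $\dim\cE_S\le7$ and $\dim H^*(\cE_S;\QQ)\le\beta+4|S|$, where $\beta$ does not depend on $S$.
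\end{lem}
\begin{proof}
A limit of conjugates of $L_1$ is conjugate to $L_1$ if the axes converge. If the axes escape, the identity components tend to a line of translations, and at most one other component survives, as a family of half-turns. So the limit is conjugate into $L_2$. Limits of conjugates of $L_2$ or of $D_p$ are conjugate into $L_2$ or $D_p$ respectively. Hence $\cE_S$ is closed.

Suppose that $\Gamma_k\in\cX_S$ converges to $\Gamma\notin\cK$. By Lemma \ref{jor}, for each $r$ the group $\gen{\Gamma_k\cap B_r}$ is elementary for large $k$. Letting $r$ grow slowly with $k$, we see that $\Gamma$ is a limit of elementary subgroups of the $\Gamma_k$. These lie in $\cE_S$, by the classification of elementary discrete subgroups of $\PG$. So $\cX_S\cup\cE_S$ is closed. Its discrete members are dense in it and have non-empty domain of discontinuity, so it lies in $\cC_0$.

Up to conjugacy in $G$, the closed subgroups of $L_1$ and $L_2$ consist of finitely many single groups and finitely many families parametrized by a translation length. This stratifies $\cE_\emptyset$ by finitely many manifolds, each a homogeneous space of $G$ or the product of one with an interval. They have dimension at most $7$ and finite Betti numbers. Each $p\in S$ adds two strata, the conjugacy classes of $\ZZ/p$ and of $D_p$. The first is the space of geodesics of $\HH^3$, and the second is a quotient of $G$ by a finite group. Each has $\dim H_c^*(\,\cdot\,;\QQ)\le2$. The bound follows from the exact sequences of the stratification.
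\end{proof}

\section{Putting the three cases together}
\label{glu}

Since $\cK$ is open in $\cC$, each class constructed above extends by zero to $\cC$. We can now state and prove the main result.

\begin{thm}[Main Theorem]
\label{main}
Let $\cC$ be the Chabauty space of $\PC$, let $\cC_0$ be the component of the trivial group, and let $\cK$ be the set of non-elementary discrete groups.
\begin{itemize}
\item[(1)] $H_c^*(\cK)\cong H^*_{\mathrm{alg}}(\cK)$, and the same holds for every hereditary subset of $\cK$.
\item[(2)] Let $\Lambda_1,\dots,\Lambda_s$ be pairwise non-conjugate groups of compact hyperbolic $3$-manifolds with non-empty totally geodesic boundary. Their conjugates and the trivial group form a wedge $Z\subset\cC_0$ of one-point compactifications of the manifolds $G/N(\Lambda_i)$. The restriction $H^*(\cC;\ZZ)\to H^*(Z;\ZZ)$ is onto.
\item[(3)] For every $k\ge1$, both $H^k(\cC_0;\QQ)$ and $H^k(\cC;\QQ)$ have countably infinite dimension.
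\end{itemize}
\end{thm}
\begin{proof}
Part (1) is Proposition \ref{compare}. Part (2) is Proposition \ref{rigid}, since the reduced cohomology of $Z$ is $\bigoplus_iH_c^*(\cF(\Lambda_i))$.

The cohomology of a compact metrizable space is countable. For (3) it thus suffices to show that $H^k(\cC;\QQ)\to H^k(\cC_0;\QQ)$ has infinite rank. For $k\le6$ this follows from (2) and Lemma \ref{examples}.

Let $k\ge7$, and put $n=k-3$. For each set of $n$ distinct primes $p_1<\dots<p_n$ in $S$, take the reflection group $\Lambda\subset\PG\subset G$ of a hyperbolic $n$-gon with angles $\pi/p_1,\dots,\pi/p_n$. These $\binom{|S|}{n}$ planar groups are pairwise non-isomorphic, and $\cF(\Lambda)\subset\cX_S$. We have $\dim\cT(\Lambda)=n-3$, so $\dim\cF(\Lambda)=k$.

Every automorphism of $\Lambda$ is induced by a homeomorphism of the quotient orbifold \cite{Mac}. As the angles are distinct, every automorphism is inner. Inner automorphisms act on $\cT(\Lambda)\times G$ by a translation in each fiber $G$, so they preserve orientation. Hence $\cF(\Lambda)$ is orientable and $H_c^k(\cF(\Lambda))=\ZZ$. Proposition \ref{planar} now gives $\binom{|S|}{n}$ classes in $H_c^k(\cK)$ that remain linearly independent in $H^k_c(\cX_S;\QQ)$. Consider the exact sequence
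\[
H^{k-1}(\cE_S;\QQ)\longrightarrow H_c^k(\cX_S;\QQ)\longrightarrow H^k(\cX_S\cup\cE_S;\QQ).
\]
By Lemma \ref{elem}, our classes span a space of dimension at least $\binom{|S|}{n}-\beta-4|S|$ on the subset $\cX_S\cup\cE_S$ of $\cC_0$. Since $n\ge4$, this tends to infinity with $|S|$.
\end{proof}

The corollaries below concern manifolds only. The first should be compared with the simple connectivity theorems of \cite{BC1} and \cite{Klo}.

\begin{cor}
\label{pi1}
The fundamental group of the space $\cH$ of framed hyperbolic $3$-manifolds of infinite volume, based at the trivial group, maps onto $\ZZ^{\NN}$. So does that of $\cC$. Neither space is semilocally simply connected at the trivial group.
\end{cor}
\begin{proof}
For $\Lambda$ as in Lemma \ref{examples}, a line joining two different ends of $\cF(\Lambda)$ closes up to a loop in $\cH$ through the trivial group. Some class of $H_c^1(\cF(\Lambda))$ takes the value $1$ on this loop. As the injectivity radius grows, all of $\cF(\Lambda)$ converges to the trivial group.

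We choose inductively such loops $\gamma_i$, shrinking to the base point, and maps $e_i:\cC\to S^1$. Take $\gamma_i$ inside a neighborhood of the base point on which $e_1,\dots,e_{i-1}$ lift to $\RR$, with these neighborhoods nested. Since $H^1(\cC;\ZZ)$ is the group of homotopy classes of maps to $S^1$, Theorem \ref{main}(2) provides $e_i$ of degree $1$ on $\gamma_i$ and of degree $0$ on the earlier loops.

For any integers $n_i$, the infinite concatenation $\gamma_1^{n_1}\gamma_2^{n_2}\cdots$ is a continuous loop in $\cH$, and $e_i$ has degree $n_i$ on it. So the degrees of the $e_i$ define the required surjections. The loops $\gamma_i$ are arbitrarily small and are essential in $\cC$.
\end{proof}

\begin{cor}
Let $\overline{\cH}$ be the closure of $\cH$ in $\cC$. Then $H^k(\overline{\cH};\QQ)$ is infinite dimensional for $1\le k\le6$, and $H^{6g}(\overline{\cH};\ZZ)\ne0$ for every $g\ge2$.
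\end{cor}
\begin{proof}
The wedges $Z$ lie in $\cH$, so Theorem \ref{main}(2) and Lemma \ref{examples} give the first claim. For the second, let $\Lambda$ be a Fuchsian group of a closed surface of genus $g$, so that $\dim\cF(\Lambda)=6g$. Let $\cX$ be the torsion-free part of $\cX_\emptyset$. Proposition \ref{planar} gives a class that is non-zero in $H_c^{6g}(\cX)$. By Lemma \ref{elem}, $\overline{\cX}\setminus\cX$ has dimension at most $7$, so the class remains non-zero on $\overline{\cX}\subset\overline{\cH}$.
\end{proof}

\section{Future work and related topics}
\label{future}

Theorem \ref{main} determines the rational cohomology groups of $\cC_0$ up to isomorphism. It does not give a basis for them, nor does it determine the integral cohomology or the homotopy type.

Proposition \ref{compare} shows where to look for the rest. The part of $R_p$ made of tuples generating a group isomorphic to a given $\Lambda$ is a disjoint union of copies of $DF(\Lambda)$. So the missing information is the compactly supported cohomology of the classical deformation spaces $AH(M)=DF(\pi_1M)/G$. Lemma \ref{acyclic} supplies it for acylindrical manifolds without torus boundary. For most other manifolds we expect the following question to have a positive answer.

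\begin{ques}
Let $M$ be a compact hyperbolizable $3$-manifold with non-abelian fundamental group. Suppose that $M$ contains an essential disk or annulus, and is not an interval bundle over a closed surface. Is $H_c^*(AH(M))=0$?
\end{ques}

If so, only acylindrical manifolds and closed surfaces would contribute to the cohomology of the torsion-free part of $\cK$. Handlebodies are the natural first case.

\end{document}
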